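\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sedimentation of randomly distributed particles]
{Sedimentation of randomly distributed particles in Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ identical inertialess rigid spheres of radius $R$ settling in a Stokes flow, and we prove propagation of chaos. The centres are drawn independently from a bounded density and conditioned not to overlap. If $R=o(N^{-1/3}(\log N)^{-5/2})$, the empirical measure follows the transport-Stokes equation on every bounded time interval. In each Wasserstein distance the error is at most of the order of the initial error plus the volume fraction, and the minimal distance stays at least of order $N^{-2/3}$. We also prove a deterministic mean-field limit that allows clusters of nearly touching spheres, and we show that a vanishing volume fraction alone does not imply the mean-field limit.
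\end{abstract}

\maketitle

\section{Introduction}

Let $B_i=B(x_i,R)$, $1\le i\le N$, be balls with disjoint closures. The fluid around them obeys
\begin{equation}\label{stokes}
-\Delta u^N+\nabla p^N=0,\qquad \div u^N=0\qquad\text{on }\R^3\setminus\bigcup_i\overline{B_i},
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
u^N=V_i+\Omega_i\times(x-x_i)\ \text{ on }\partial B_i,\qquad \lim_{|x|\to\infty}u^N(x)=0 .
\end{equation}
Each sphere has weight $g/N$, where $g$ is a unit vector, and has no inertia. With $\sigma=2D(u^N)-p^N\mathbb I$ and $n$ the outer normal to $B_i$, the motion is given by
\begin{equation}\label{ode}
\dot x_i=V_i,\qquad \int_{\partial B_i}\sigma n+\frac gN=0,\qquad \int_{\partial B_i}(x-x_i)\times\sigma n=0 .
\end{equation}
This system has a unique global solution, see Proposition \ref{global}. We set
\[
\rho^N(t)=\frac1N\sum_{i=1}^N\delta_{x_i(t)},\qquad \rho_0^N=\rho^N(0),\qquad \kappa=\frac1{6\pi NR},\qquad \phi=NR^3,
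\]
and we write $d_{ij}=|x_i-x_j|$ and $d_{\min}=\min_{i\ne j}d_{ij}$. An isolated sphere falls with velocity $\kappa g$, and $\phi$ measures the volume fraction. When $\phi\to0$, one expects $\rho^N$ to be close to the solution of the transport-Stokes equation
\begin{equation}\label{TS}
\left\{\begin{aligned}
&\partial_t\rho+\div((\kappa g+u)\rho)=0,\qquad \rho(0)=\rho_0,\\
&-\Delta u+\nabla p=\rho g,\qquad \div u=0 .
\end{aligned}\right.
\end{equation}

\begin{remark}[About the scaling]
The solution of \eqref{TS} depends on $N$ and $R$ only through the translation by $\kappa gt$. The setting of Mecherbet \cite{Me} is the case $R=r_0/N$, up to a fixed change of the unit of time.
\end{remark}

Jabin and Otto \cite{JO} identified the regime in which the spheres fall almost independently. H\"ofer \cite{Ho} derived \eqref{TS} for non-rotating spheres when $d_{\min}(0)\gtrsim N^{-1/3}$ and $\phi\log N\to0$. Mecherbet \cite{Me} included rotations and lowered the minimal distance to $N^{-1/2}$, for small $r_0$ and on a short time interval. She singled out $N^{-2/3}$, the minimal distance of a random sample, as the threshold to be reached. H\"ofer and Schubert \cite{HS1} obtained estimates in all Wasserstein distances under the assumptions of \cite{Ho}, and identified the correction of order $\phi$. They note in \cite{HS2} that the smallness of $r_0$ is not needed above the threshold $N^{-1/2}$.

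The closest work to ours is \cite{HS3}. There H\"ofer and Schubert prove propagation of chaos in $\R^3$ for point particles with a non-attractive kernel of singularity $|x|^{-\alpha}$, $\alpha<1$. Sedimentation is the critical case $\alpha=1$. They indicate that their method covers spheres with $d_{\min}(0)\gg N^{-2/3}$, under further conditions which include $Nd_{ij}d_{ik}\gg1$. These conditions exclude random data, and propagation of chaos for sedimentation is stated in \cite{HS3} as an open problem. The recent methods of \cite{BDJ,NS} for singular kernels concern explicit binary interactions and do not apply to \eqref{stokes}--\eqref{ode}. In this paper we solve the problem for every radius in the dilute range $R\ll N^{-1/3}$, up to a logarithmic factor.

\subsection{Assumptions and main results}
Throughout, $\rho_0$ is a bounded probability density on $\R^3$, the radius $R>0$ depends on $N$, and $W_p$ is the Wasserstein distance of order $p$.

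\begin{definition}[Random configurations]
We denote by $\mathbb P_N$ the law of $N$ independent points of density $\rho_0$, conditioned on $d_{\min}>2R$.
\end{definition}

\begin{theorem}\label{thm1}
Assume that $\rho_0$ has a finite second moment and that
\begin{equation}\label{range}
R=o\big(N^{-1/3}(\log N)^{-5/2}\big).
\end{equation}
Let the initial centres have law $\mathbb P_N$. For all $T,\eta>0$ there exist $C=C(\rho_0,T,\eta)$ and $N^*$ such that, for $N\ge N^*$, the following holds with probability at least $1-\eta$. For all $t\in[0,T]$ and $p\in[1,\infty]$,
\begin{align}
d_{\min}(t)&\ge C^{-1}N^{-2/3},\label{main1}\\
W_p(\rho^N(t),\rho(t))&\le C\big(W_p(\rho_0^N,\rho_0)+\phi\big).\label{main2}
\end{align}
In particular $\sup_{t\le T}W_1(\rho^N(t),\rho(t))\to0$ in probability.
\end{theorem}

For compactly supported $\rho_0$ the rate in $W_1$ is $N^{-1/3}+\phi$, see \eqref{initW}. No measure with $N$ atoms can do better than $N^{-1/3}$, see \eqref{lowerW}. The rate is therefore optimal when $R\lesssim N^{-4/9}$, and in particular for $R=r_0/N$ with any $r_0>0$. The term $\phi$ has the size of Einstein's correction, which is present already for well-separated spheres \cite{HS1}.

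When $R\gg N^{-2/3}$, a random configuration contains many nearly touching spheres. We handle them by a deterministic result.

\begin{definition}[Clusters]\label{defcl}
Given $\delta>0$, link $i$ and $j$ when $d_{ij}<\delta$. The connected components are called clusters. For a cluster $b$, let $m_b$ be its cardinality and $d_b(x)=\min_{k\in b}|x-x_k|$. We set $m=\max_bm_b$ and
\[
\ell=m^{5/2}R+\frac{m-1}{NR},\qquad
\Sigma_{q,s}(r)=\max_i\frac1N\sum_{b\not\ni i,\ d_b(x_i)\le r}\frac{m_b^q}{d_b(x_i)^s},\qquad
\Sigma_{q,s}=\Sigma_{q,s}(\infty).
\]
\end{definition}

\begin{theorem}\label{thm2}
Consider initial configurations such that $W_1(\rho_0^N,\rho_0)\to0$. Assume that, for some $\delta$ depending on $N$, they satisfy
\begin{gather}
\lim_{r\to0}\limsup_{N\to\infty}\Sigma_{1,2}(r)=0,\label{H1}\\
\phi(\Sigma_{5,2}+\Sigma_{5,3})\to0,\qquad \ell/\delta\to0,\qquad m\delta\to0.\label{H2}
\end{gather}
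There is $C=C(\|\rho_0\|_\infty)$ such that for every $T>0$, all large $N$, all $t\in[0,T]$ and $p\in[1,\infty]$,
\[
W_p(\rho^N(t),\rho(t))\le Ce^{Ct}\big(W_p(\rho_0^N,\rho_0)+\ell+\phi\,\Sigma_{5,2}|_{t=0}\big).
\]
Moreover $d_{ij}(t)\ge\frac12e^{-Ct}d_{ij}(0)$ whenever $i$ and $j$ start in different clusters.
\end{theorem}

Nothing is assumed on the gaps inside a cluster. For instance, the minimal distance assumption of \cite{Ho,HS1} can be replaced by a bound on the concentration.

\begin{corollary}\label{cor}
Let $N^{2/3}R\to\infty$, $\phi\log N\to0$ and $W_1(\rho_0^N,\rho_0)\to0$. Assume that initially every ball of radius $N^{-1/3}$ contains at most $M$ centres, with $M$ fixed. Then \eqref{main2} holds on $[0,T]$ for large $N$, with $C=C(\rho_0,T,M)$.
\end{corollary}

One might hope that $\phi\to0$ and the convergence of $\rho_0^N$ always suffice. They do not, even when $\kappa\to0$.

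\begin{theorem}\label{thm3}
Let $g=e_3$ and $\rho_0=\mathbf 1_{[0,1]^3}$. There exist $t_0,c,C>0$ with the following property. For all integers $n\ge C$ and $k\ge2$ there is an initial configuration with $NR\asymp n^2$ and $\phi\asymp k^{-2}$, in which every ball of radius $1/n$ contains at most $CN/n^3$ centres, and such that
\[
W_1(\rho_0^N,\rho_0)\le C/n,\qquad W_1(\rho^N(t_0),\rho(t_0))\ge c .
\]
\end{theorem}

\subsection{Discussion of the method and of the assumptions}
Theorem \ref{thm2} rests on a method of reflections in which whole clusters, rather than single spheres, are reflected. The motion inside a cluster is controlled by energy estimates only. They give $|V_i-V_j|\lesssim d_{ij}+\ell$, so that the dynamics is bi-Lipschitz above the scale $\ell$. We write the reflections with orthogonal projections, as in \cite{Luke,Ho}. Moment conditions on clusters appear in the homogenization of static stiff inclusions \cite{DG,GG}. The Wasserstein estimate follows Hauray \cite{Ha}, in the form given in \cite{HS2,HS3}.

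This argument stops at $R\sim N^{-2/3}$, because a close pair then falls fast enough to reach other particles. For smaller radii we follow the products $Nd_{ij}d_{ik}$. The observation that the two members of a pair do not move relative to each other at leading order, so that these products govern the distances, is taken from \cite{HS3}. For random data the products need not be large, and three-body encounters must be taken into account. We show that the products stay above $1/L$, with $L=(\log N)^{2/3}$. By a Liouville argument, of the kind used to exclude the collapse of point vortices \cite{MP}, the probability that some isolated triple crosses this level is $O(L^{-2}\log N)$. Above this level, perturbations grow at most like $e^{CLt}$. Since $(\log N)^{1/2}\ll L\ll\log N$, the crossing is unlikely and the true triples stay close to the isolated ones.

The logarithm in \eqref{range} comes from the largest random cluster, which has about $\log N$ spheres. We do not know whether Theorem \ref{thm1} holds under the sole assumption $\phi\to0$. Theorem \ref{thm3} shows that a proof would have to use more than the convergence of the initial density.

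\subsection{Plan of the paper and notation}
Section \ref{s2} collects estimates on the Stokes problem, and Section \ref{s3} develops the method of reflections. Theorems \ref{thm2}, \ref{thm1} and \ref{thm3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The appendix contains a packing lemma and the lubrication estimates.

The Oseen tensor is $\Phi(x)=\frac1{8\pi}\big(\frac{\mathbb I}{|x|}+\frac{x\otimes x}{|x|^3}\big)$. The kernel $K=\Phi g$ is even and satisfies
\begin{equation}\label{K}
|\nabla^kK(x)|\lesssim|x|^{-1-k},\qquad |K(x)-K(y)|\lesssim|x-y|\,(|x|^{-2}+|y|^{-2}).
\end{equation}
Unless stated otherwise, the constant in $\lesssim$ depends at most on $\rho_0$, and $\asymp$ means $\lesssim$ in both directions. The average of $w$ over $\partial B_i$ is denoted by $[w]_i$.

\section{Preliminaries on the Stokes problem}\label{s2}

Let $\cH$ be the space of divergence-free fields in $\dot H^1(\R^3)$, with scalar product $\langle v,w\rangle=\int\nabla v:\nabla w=2\int D(v):D(w)$ and norm $\|\cdot\|$. For a set of indices $a$, let $\cR_a\subset\cH$ consist of the fields that are rigid motions on each $B_i$, $i\in a$. Let $Q_a$ be the orthogonal projection onto $\cR_a^\perp$. Note that $Q_a\psi$ depends only on $D(\psi)$ in these balls. We write $\cR$ when $a=\{1,\dots,N\}$. Extended rigidly to the balls, $u^N$ is characterized by
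\begin{equation}\label{weak}
u^N\in\cR,\qquad \langle u^N,w\rangle=\frac1N\sum_ig\cdot w(x_i)\quad\text{for all }w\in\cR,
\end{equation}
and $V_i=[u^N]_i$. As long as the closed balls are disjoint, the velocities of the spheres depend smoothly on the centres. This is classical, see for instance \cite{HPS}. It follows by pulling back the problem with a volume-preserving diffeomorphism that is a translation near each ball.

\subsection{Case of one sphere}
Define $U_i\in\cH$ by $\langle U_i,w\rangle=N^{-1}g\cdot[w]_i$. This is the flow of a translating sphere \cite{KK}:
\begin{equation}\label{Ui}
U_i=\kappa g\ \text{ on }B_i,\qquad U_i=\frac1N\Big(K+\frac{R^2}6\Delta K\Big)(\cdot-x_i)\ \text{ outside }B_i .
\end{equation}
By \eqref{weak}, $u^N$ is the orthogonal projection of $\sum_iU_i$ onto $\cR$. We have $\|U_i\|^2=\kappa/N$. Since the direction $g$ is arbitrary, it follows that
\begin{equation}\label{trace}
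\|U_i\|\lesssim N^{-1}R^{-1/2},\qquad |[w]_i|\lesssim R^{-1/2}\|w\|\quad\text{for all }w\in\cH,
\end{equation}
and that $[w]_i=0$ for $w\in\cR_{\{i\}}^\perp$.

\subsection{Case of an arbitrary group of spheres}
For any set of indices $a$, define $m_a$ and $d_a$ as in Definition \ref{defcl}, and put
\[
\mu_a=m_a^{5/2}R^{3/2},\qquad \cO_a=\bigcup_{i\in a}B(x_i,4m_aR),\qquad v_a=\sum_{i\in a}U_i .
\]
The constants in the next lemma do not depend on the gaps between the spheres.

\begin{lemma}\label{cluster}
\textup{(i)} For $\psi\in\cH$ we have $\|Q_a\psi\|\lesssim\mu_a\|\nabla\psi\|_{L^\infty(\cO_a)}$.

\textup{(ii)} For $w\in\cR_a^\perp$, $k\ge0$ and $d_a(x)>8m_aR$, we have $|\nabla^kw(x)|\le C_k\,\mu_a\,d_a(x)^{-2-k}\|w\|$.
\end{lemma}

\begin{proof}
(i) Let $G=\|\nabla\psi\|_{L^\infty(\cO_a)}$. Consider a connected component $J$ of $\bigcup_{i\in a}B(x_i,2R)$. Suppose that it contains $k$ centres, and let $z$ be one of them. Then $J\subset B(z,4kR)\subset\cO_a$. On this ball the field
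\[
\mathcal A(z+y)=\int_0^1s\,\big(\psi(z+sy)-\psi(z)\big)\times y\,ds
\]
satisfies $\curl\mathcal A=\psi-\psi(z)$, $|\mathcal A|\lesssim(kR)^2G$ and $|\nabla\mathcal A|\lesssim kRG$. The balls $B(x_i,2R)$ have bounded overlap. Hence there is $\chi_J\in C_c^\infty(J)$ that equals $1$ on the $k$ particles of $J$ and satisfies $|\nabla^l\chi_J|\lesssim R^{-l}$ for $l\le2$. The gradient of $\psi_J=\curl(\chi_J\mathcal A)$ is $O(k^2G)$, so that $\|\psi_J\|^2\lesssim k^5R^3G^2$. The $\psi_J$ have disjoint supports, and $\psi-\sum_J\psi_J$ is constant on each $B_i$, $i\in a$. Thus $\|Q_a\psi\|\le\|\sum_J\psi_J\|\lesssim\mu_aG$.

(ii) Let $f$ be a smooth field supported in a small neighbourhood of $x$, and let $|\alpha|=k$. Then
\[
\int w\cdot\partial^\alpha f=\langle w,\Phi*\partial^\alpha f\rangle=\langle w,Q_a(\Phi*\partial^\alpha f)\rangle .
\]
On $\cO_a$ we have $|\nabla\Phi*\partial^\alpha f|\le C_kd_a(x)^{-2-k}\|f\|_{L^1}$. We conclude by (i) and duality.
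\end{proof}

\subsection{Case of nearly touching spheres}
Here we rescale so that $R=1$. For a pair $e=\{i,j\}$, let $h_e=d_{ij}-2$ be its gap. For $Z\in(\R^3)^N$, let $h_e'(Z)=(Z_i-Z_j)\cdot(x_i-x_j)/d_{ij}$. For $w\in\cR$ we write $h_e'(w)$ for the value at $Z_i=w(x_i)$. Let $h_0=1/100$ and $E=\{e:h_e<h_0\}$.

\begin{lemma}\label{lub}
There is a continuous function $\Theta(h)\asymp1/h$ on $(0,h_0]$ with the following property. For every $Z$ there is $\varphi\in\cH$ such that $\varphi=Z_i$ on each $B_i$, $\|\nabla\varphi\|_{L^1}\le C_N|Z|$, and for all $w\in\cR$
\[
\Big|\langle w,\varphi\rangle-\sum_{e\in E}\Theta(h_e)h_e'(Z)h_e'(w)\Big|\le C_N|Z|\,\|w\|\Big(1+\sum_{e\in E}|\log h_e|\Big)^{1/2}.
\]
The constant $C_N$ depends only on $N$.
\end{lemma}

The proof is in the appendix. It uses test functions of the type constructed in \cite{HT}. The following consequence is the inertialess analogue of the theorem of Hillairet and Sabbagh \cite{HSa}.

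\begin{proposition}\label{global}
The system \eqref{stokes}--\eqref{ode} has a unique global solution, and no collision occurs.
\end{proposition}

\begin{proof}
Constants may depend here on $N$, $R$, the initial positions and a time horizon. By \eqref{trace}, $\|u^N\|$ and the velocities are bounded, hence so are the positions. Apply Lemma \ref{lub} with $Z_i=x_i$ and $w=u^N$. Then $h_e'(Z)=2+h_e$ and $h_e'(w)=\dot h_e$, and $\langle w,\varphi\rangle$ is bounded by \eqref{weak}. The function $\Lambda=\sum_{e\in E}\int_{h_e}^{h_0}(2+s)\Theta(s)\,ds$ therefore satisfies $|\dot\Lambda|\le C(1+\Lambda)^{1/2}$. So $\Lambda$ stays bounded, and the gaps stay bounded from below.
\end{proof}

\subsection{Case of two spheres}
Let $a=\{i,j\}$ and $\zeta=(x_i-x_j)/R$. Let $A$ be a trace-free matrix, and let $\psi\in\cH$ satisfy $\nabla\psi=A$ on $B_i\cup B_j$. By scaling, the formulas
\begin{equation}\label{SB}
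[(I-Q_a)v_a]_i=\kappa g+\frac{\cS(\zeta)}{NR},\qquad -[Q_a\psi]_i=R\,\cB(\zeta)A
\end{equation}
define two smooth functions on $\{|\zeta|>2\}$ that do not depend on $N$ or $R$. Here $\cB(\zeta)$ is a linear map from matrices to vectors. These are the classical two-sphere mobility functions \cite{KK}. We prove the properties that we need.

\begin{lemma}\label{two}
The function $\cS$ is even, $\cB$ is odd, and
\begin{gather}
|\cS(\zeta)-K(\zeta)|\lesssim|\zeta|^{-3},\qquad|\cB(\zeta)|\lesssim1,\label{two1}\\
|\zeta|^2|\nabla\cS(\zeta)|+|\zeta||\nabla\cB(\zeta)|\le C_h\qquad\text{if }|\zeta|\ge2+h,\ h>0,\label{two2}\\
\big|\zeta\cdot(A\zeta+2\cB(\zeta)A)\big|\lesssim|A|\,h|\log h|^{1/2}\qquad\text{if }h=|\zeta|-2<h_0.\label{two3}
\end{gather}
\end{lemma}

\begin{proof}
We normalize the radius and the weights to $1$. The parities follow from the isometry $w\mapsto w(x_i+x_j-\cdot)$ of $\cH$, which exchanges the balls. Both functions are bounded by \eqref{trace} and Lemma \ref{cluster}(i). It is thus enough to prove \eqref{two1} and \eqref{two2} for large $|\zeta|$.

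For $v\in\cH$ we have $Q_av=w_i+w_j$ as soon as $w_i=Q_{\{i\}}(v-w_j)$ and $w_j=Q_{\{j\}}(v-w_i)$. Translate each unknown so that its ball is centred at the origin, and call $Q$ the projection for that ball. The coupling operators become $w\mapsto Q(w(\cdot\pm\zeta))$ on the range of $Q$. By Lemma \ref{cluster} their norms are $O(|\zeta|^{-3})$, and their derivatives in $\zeta$ are $O(|\zeta|^{-4})$. So the system is solved by a Neumann series. For $v=v_a$ the data are $O(|\zeta|^{-2})$, with derivatives $O(|\zeta|^{-3})$. For $v=\psi$ they do not depend on $\zeta$. Now $[Q_av]_i=[w_j]_i$, and Lemma \ref{cluster}(ii) gives
\[
\nabla_\zeta^k[Q_av_a]_i=O(|\zeta|^{-4-k}),\qquad \nabla_\zeta^k[Q_a\psi]_i=O(|A||\zeta|^{-2-k}),\qquad k=0,1.
\]
Together with \eqref{Ui}, this proves \eqref{two1} and \eqref{two2}.

For \eqref{two3}, choose $\psi$ affine on a ball containing $B_i\cup B_j$, with $\|\psi\|+\|\nabla\psi\|_\infty\lesssim|A|$. The field $w=(I-Q_a)\psi$ satisfies $w(x_i)-w(x_j)=A\zeta+2\cB(\zeta)A$. Apply Lemma \ref{lub} to the two balls, with $Z_i=\zeta/|\zeta|$ and $Z_j=0$. Since $\varphi\in\cR_a$, we have $|\langle w,\varphi\rangle|=|\langle\psi,\varphi\rangle|\le\|\nabla\psi\|_\infty\|\nabla\varphi\|_{L^1}\lesssim|A|$. This gives \eqref{two3}.
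\end{proof}

\section{Analysis of the stationary problem}\label{s3}

In this section time is fixed. The indices are partitioned into sets, still called clusters, such that $d_{ij}\ge\delta$ when $i$ and $j$ are in different clusters. The clusters need not be connected. We keep the notation of Definition \ref{defcl} and set
\[
\varepsilon=m^{5/2}R/\delta+\phi\,\Sigma_{5,3}.
\]

\subsection{The method of reflections for clusters}

\begin{proposition}\label{reflection}
There is a universal $\varepsilon_0>0$ such that the following holds if $\varepsilon\le\varepsilon_0$. For each cluster $a$ there is $\psi_a\in\cH$ such that
\begin{equation}\label{repr}
u^N=(I-Q_a)(v_a+\psi_a),\qquad \psi_a=\frac1N\sum_{k\notin a}K(\cdot-x_k)+r_a\quad\text{on }\cO_a .
\end{equation}
For all clusters $a,a'$, possibly equal, and all $i\in a$, $j\in a'$, we have
\begin{gather}
\|\nabla\psi_a\|_{L^\infty(\cO_a)}\lesssim\Sigma_{1,2},\qquad \|\nabla r_a\|_{L^\infty(\cO_a)}\lesssim\varepsilon\Sigma_{1,2},\label{r1}\\
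|r_a(x_i)|\lesssim(m^{5/2}R+\phi\Sigma_{5,2})\Sigma_{1,2},\label{r2}\\
|\psi_a(x_i)-\psi_{a'}(x_j)|\lesssim\Sigma_{1,2}\,d_{ij},\qquad |r_a(x_i)-r_{a'}(x_j)|\lesssim\varepsilon\Sigma_{1,2}\,d_{ij}.\label{r3}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{1. Construction.} For small $\varepsilon_0$ we have $\delta>16mR$. So if $i\in a\neq b$ and $x\in B(x_i,4m_aR)$, then $d_b(x)\ge d_b(x_i)/2\ge\delta/2>8mR$. We look for $w_a\in\cR_a^\perp$ such that
\[
w_a=-Q_a(v_a+\psi_a),\qquad \psi_a=\sum_{b\ne a}(v_b+w_b).
\]
The two parts of Lemma \ref{cluster} give
\[
\mu_a^{-1}\Big\|Q_a\sum_{b\ne a}w_b\Big\|\lesssim\max_{i\in a}\sum_{b\ne a}\frac{\mu_b\|w_b\|}{d_b(x_i)^3}\le\phi\Sigma_{5,3}\max_b\mu_b^{-1}\|w_b\| .
\]
The system is therefore solvable by contraction. The field $\sum_b(v_b+w_b)$ equals $(I-Q_a)(v_a+\psi_a)$ for every $a$, so it lies in $\cR$. It differs from $\sum_iU_i$ by an element of $\cR^\perp$. Hence it is $u^N$.

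\textbf{2. Pointwise bounds.} Let $G=\max_a\|\nabla\psi_a\|_{L^\infty(\cO_a)}$, which is finite. By \eqref{trace} and Lemma \ref{cluster}(i), $\|w_b\|\lesssim m_bN^{-1}R^{-1/2}+\mu_bG$. Put
\[
K_b=\frac1N\sum_{k\in b}K(\cdot-x_k),\qquad f_b=v_b+w_b-K_b,\qquad r_a=\sum_{b\ne a}f_b .
\]
On $\{d_b\ge\delta/2\}$, for $k=0,1$, formula \eqref{Ui} and Lemma \ref{cluster}(ii) yield
\begin{equation}\label{fb}
|\nabla^kK_b|\lesssim\frac{m_b}{N}\,d_b^{-1-k},\qquad |\nabla^kf_b|\lesssim s_b\,d_b^{-2-k},\qquad s_b=m^{5/2}R\,\frac{m_b}N+m_b^5R^3G .
\end{equation}
Since $\sum_{b\not\ni i}s_bd_b(x_i)^{-3}\le\varepsilon(\Sigma_{1,2}+G)$, we get $G\lesssim\Sigma_{1,2}+\varepsilon G$. Thus $G\lesssim\Sigma_{1,2}$ for small $\varepsilon_0$, and \eqref{r1} and \eqref{r2} follow from \eqref{fb}.

\textbf{3. Differences.} Let $n\in\{1,2\}$, and let $f$ satisfy $|\nabla^kf|\le s\,d_b^{-n-k}$ on $\{d_b\ge\delta/2\}$ for $k=0,1$. We claim that
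\[
\big|\mathbf 1_{i\notin b}f(x_i)-\mathbf 1_{j\notin b}f(x_j)\big|\lesssim s\,d_{ij}\Big(\frac{\mathbf 1_{i\notin b}}{d_b(x_i)^{n+1}}+\frac{\mathbf 1_{j\notin b}}{d_b(x_j)^{n+1}}\Big).
\]
We may assume that $d_b(x_i)\ge d_b(x_j)$ and $i\notin b$. If $d_{ij}\le d_b(x_i)/2$, then $d_b\ge d_b(x_i)/2$ on the segment $[x_i,x_j]$, and the mean value inequality applies. Otherwise both $d_b(x_i)$ and $d_b(x_j)$ are at most $2d_{ij}$, and we bound the two terms separately. This proves the claim. Applying it to $K_b$ and $f_b$ and summing over $b$ gives \eqref{r3}.
\end{proof}

\subsection{Leading terms of the velocities}

\begin{corollary}\label{vel}
If $\varepsilon\le\varepsilon_0$, then for every cluster $a$, every $i\in a$ and every $j$,
\begin{gather}
\Big|V_i-\kappa g-\frac1N\sum_{k\notin a}K(x_i-x_k)\Big|\lesssim(1+\Sigma_{1,2})(\ell+\phi\Sigma_{5,2}),\label{vel1}\\
|V_i-V_j|\lesssim(1+\Sigma_{1,2})(d_{ij}+\ell).\label{vel2}
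\end{gather}
\end{corollary}

\begin{proof}
By \eqref{repr},
\begin{equation}\label{split}
V_i=[(I-Q_a)v_a]_i+[(I-Q_a)\psi_a]_i .
\end{equation}
The first term equals $\kappa g$ if $m_a=1$, and it is $O(m_a/(NR))$ by \eqref{trace}. So it always differs from $\kappa g$ by $O((m-1)/(NR))$. For the second term, \eqref{trace}, Lemma \ref{cluster}(i) and \eqref{r1} give
\begin{equation}\label{second}
\big|[(I-Q_a)\psi_a]_i-\psi_a(x_i)\big|\lesssim m^{5/2}R\,\Sigma_{1,2}.
\end{equation}
We conclude by \eqref{r2} and \eqref{r3}.
\end{proof}

\section{Control of the Wasserstein distance and of the clusters}\label{s4}

\subsection{Reminder on the limiting equation}
For a bounded probability density $\rho_0$, equation \eqref{TS} has a unique global solution that is bounded in $L^1\cap L^\infty$, see \cite{Ha,HS1}. It satisfies $u=K*\rho$ and $\rho(t)=(Y_t)_\#\rho_0$, where $Y_t$ is the volume-preserving flow of $\kappa g+u$. In particular
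\begin{equation}\label{A0}
A_0:=\sup_{t,x}\int|x-y|^{-2}\rho(t,y)\,dy\lesssim1 .
\end{equation}
By \eqref{K}, $\nabla u$ is continuous, bounded, and $\frac12$-H\"older in $x$ uniformly in time. For small $c$, the balls $B(x_i,cN^{-1/3})$ carry at most half of the mass of $\rho_0$. Hence every configuration satisfies
\begin{equation}\label{lowerW}
W_p(\rho_0^N,\rho_0)\ge W_1(\rho_0^N,\rho_0)\gtrsim N^{-1/3}.
\end{equation}
We abbreviate $W_p(t)=W_p(\rho^N(t),\rho(t))$.

\begin{lemma}\label{wass}
Suppose that at each time of $[0,T^*]$ there is a symmetric reflexive relation $\sim$ on the indices such that, for every $i$,
\[
\#\{j:j\sim i\}\le m,\qquad \frac1N\sum_{j\not\sim i}d_{ij}^{-2}\le S,\qquad \Big|V_i-\kappa g-\frac1N\sum_{j\not\sim i}K(x_i-x_j)\Big|\le\mathfrak e .
\]
Then for $t\le T^*$ and $p\in[1,\infty]$, with $C=C(\|\rho_0\|_\infty)$,
\[
W_p(t)\le e^{C(1+S)t}\big(W_p(0)+\mathfrak e+(m/N)^{2/3}\big).
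\]
\end{lemma}

\begin{proof}
Let $\pi$ be an optimal coupling at time $0$, seen as a measure on $\{1,\dots,N\}\times\R^3$. Put $D_t(i,y)=|x_i(t)-Y_t(y)|$, so that $W_p(t)\le\|D_t\|_{L^p(\pi)}$. We have
\[
|\partial_tD_t(i,y)|\le\mathfrak e+\int\big|\mathbf 1_{j\not\sim i}K(x_i-x_j)-K(Y_t(y)-Y_t(y'))\big|\,\pi(dj,dy').
\]
The indices $j\sim i$ are coupled to a part of $\rho(t)$ of mass at most $m/N$. As $\rho(t)$ is bounded, they contribute $O((m/N)^{2/3})$. By \eqref{K}, the other indices contribute at most
\[
C\int\Big(\frac{\mathbf 1_{j\not\sim i}}{d_{ij}^2}+\frac1{|Y_t(y)-Y_t(y')|^2}\Big)\big(D_t(i,y)+D_t(j,y')\big)\,\pi(dj,dy').
\]
The kernel is symmetric, and its integral in one variable is at most $S+A_0$. By Schur's test this expression has $L^p(\pi)$ norm at most $C(S+A_0)\|D_t\|_{L^p(\pi)}$. Gronwall's lemma concludes.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We keep the initial partition for all times, and we denote by $\Sigma^t_{q,s}$ the sums at time $t$. Let $S=4A_0+2$. Let $C_0$ be $1+S$ times the constant in \eqref{vel2}, and let $\Gamma=4e^{C_0T}$. Let $T^*\le T$ be the largest time up to which
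\begin{equation}\label{boot}
\Sigma^t_{1,2}\le S,\qquad d_{ij}(t)\ge d_{ij}(0)/\Gamma\quad\text{for $i,j$ in different clusters}.
\end{equation}
Estimate \eqref{close} below, taken at $t=0$, shows that $T^*>0$ for large $N$.

On $[0,T^*]$ the clusters are $\delta/\Gamma$ apart and $\Sigma^t_{5,3}\le\Gamma^3\Sigma^0_{5,3}$. By \eqref{H2}, Corollary \ref{vel} applies for large $N$. From \eqref{vel2} we get, for all $i,j$,
\[
e^{-C_0t}\le\frac{d_{ij}(t)+\ell}{d_{ij}(0)+\ell}\le e^{C_0t}.
\]
Since $\ell=o(\delta)$, this gives $d_{ij}(t)\ge\frac12e^{-C_0t}d_{ij}(0)$ for different clusters, and thus $\Sigma^t_{5,2}\le4e^{2C_0t}\Sigma^0_{5,2}$. It also shows that the diameters of the clusters are at most $\Gamma(m\delta+\ell)\to0$.

We now apply Lemma \ref{wass} on $[0,t]$, with $\mathfrak e$ given by \eqref{vel1}. Since $(m-1)/N\le\ell R\le\ell^2$, we have $(m/N)^{2/3}\lesssim W_p(0)+\ell$ by \eqref{lowerW}. This proves the estimate of the theorem on $[0,T^*]$. In particular $W_1(t)\to0$ uniformly there.

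It remains to improve the bound on $\Sigma_{1,2}^t$. Fix $r>0$. A cluster within distance $r$ of $x_i$ at time $t$ was within distance $\Gamma r$ initially. For any other cluster $b$ and $k\in b$, we have $\max(d_{ik},r)\le2d_b(x_i)$ for large $N$. Therefore
\begin{equation}\label{close}
\begin{aligned}
\Sigma^t_{1,2}&\le\Gamma^2\Sigma^0_{1,2}(\Gamma r)+4\max_i\int\frac{\rho^N(t,dy)}{\max(|x_i-y|,r)^2}\\
&\le\Gamma^2\Sigma^0_{1,2}(\Gamma r)+4A_0+8r^{-3}W_1(t).
\end{aligned}
\end{equation}
By \eqref{H1}, this is at most $S-1$ if we take $r$ small and then $N$ large. Both inequalities in \eqref{boot} are strict at $T^*$, so $T^*=T$. \qed

\begin{remark}
If \eqref{H1} is weakened to $\sup_N\Sigma^0_{1,2}<\infty$, we can take $S=5\sup_N\Sigma^0_{1,2}$ and replace \eqref{close} by $\Sigma^t_{1,2}\le4e^{2C_0t}\Sigma^0_{1,2}$. The conclusion then holds on a short time interval. With $\delta=d_{\min}(0)$ this covers the configurations of \cite{Me}, for every $r_0$.
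\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\delta=N^{-1/3}/M$. A connected set of $M+1$ centres would lie in a ball of radius $N^{-1/3}$, so $m\le M$. Hence $\ell=o(N^{-1/3})$. Lemma \ref{packing} gives \eqref{H1}, \eqref{H2} and a bound on $\Sigma_{5,2}$. We conclude by Theorem \ref{thm2} and \eqref{lowerW}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}

It is enough to obtain, for each small $\eta$, a failure probability $O(\eta)+o(1)$. We treat separately the values of $N$ for which $R\ge N^{-0.65}$ and those for which $R<N^{-0.65}$.

\subsection{The initial law}
Under $\mathbb P_N$, the law of one centre given all the others is $\rho_0$ conditioned on the complement of a set of volume $O(\phi)$. Hence its law given any subfamily of the others has density at most $(1+C\phi)\rho_0$. For large $N$,
\begin{equation}\label{marg}
\text{any $k$ centres have joint density at most }2^k\rho_0^{\otimes k}.
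\end{equation}
Successive maximal couplings also give independent points $x_k'$ of law $\rho_0$ such that $x_k\ne x_k'$ with probability $O(\phi)$. In $\R^3$, under a finite second moment, the empirical measure of $N$ independent points is at expected $W_1$ distance $O(N^{-1/3})$ from their law \cite[Theorem 1]{FG}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{initW}
\mathbb E\,W_1(\rho_0^N,\rho_0)\lesssim N^{-1/3}+\phi^{1/2}.
\end{equation}
If $\rho_0$ has compact support, the same coupling gives $\phi$ in place of $\phi^{1/2}$.

\subsection{Case of large radii}
Assume $R\ge N^{-0.65}$. Then \eqref{main1} follows from $d_{\min}>2R$. Take $\delta=cN^{-1/3}$. If the cluster of a given particle has at least $k$ elements, then this particle belongs to a tree on $k$ vertices with edges shorter than $\delta$. By \eqref{marg} and Cayley's formula, this has probability at most
\[
\binom{N-1}{k-1}k^{k-2}(C\delta^3)^{k-1}\le e^{-2(k-1)},
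\]
provided $c=c(\rho_0)$ is small. It follows that $\mathbb E\,N^{-1}\sum_bm_b^{25}\lesssim1$. Outside an event of probability $O(\eta)+o(1)$ we thus have
\[
m\le1+\log N,\qquad \frac1N\sum_bm_b^{25}\le\frac1\eta,\qquad W_1(0)\le\frac{N^{-1/3}+\phi^{1/2}}\eta .
\]
For such configurations, \eqref{range} gives
\[
\ell\lesssim(\log N)^{5/2}R+N^{-0.35}\log N=o(N^{-1/3}),\qquad \phi\,m^5\log N\to0 .
\]
By Lemma \ref{packing}, every sequence of such configurations satisfies the assumptions of Theorem \ref{thm2}, with $\Sigma_{5,2}\le C(\rho_0,\eta)$. As the sequence is arbitrary, the threshold on $N$ is uniform. Theorem \ref{thm2} and \eqref{lowerW} give \eqref{main2}.

\subsection{An auxiliary three-body problem}
From now on $R<N^{-0.65}$. We set
\[
L=(\log N)^{2/3},\qquad \Gamma=\exp\big((\log N)^{3/4}\big)=N^{o(1)},\qquad \tau=N^{-0.46}.
\]
Let $\chi$ be a smooth cutoff with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For $|\xi|>2R$, put
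\[
\mathsf K(\xi)=\chi\Big(\frac{|\xi|}\tau\Big)\frac{\cS(\xi/R)}{NR},\qquad \mathsf B(\xi)=\chi\Big(\frac{|\xi|}\tau\Big)R\,\cB(\xi/R).
\]
By \eqref{two1}, $|\mathsf K(\xi)|\lesssim1/(N|\xi|)$ and $|\mathsf B(\xi)|\lesssim R$.

Let $h_*\in(0,h_0)$ be a constant, to be chosen later. Define $\mathsf K_*$ and $\mathsf B_*$ on $\R^3$ by multiplying $\mathsf K$ and $\mathsf B$ by a smooth function of $|\xi|/R$ that vanishes below $2+h_*/2$ and equals $1$ above $2+h_*$. By Lemma \ref{two}, $\mathsf K_*$ is even, $\mathsf B_*$ is odd, and
\begin{equation}\label{star}
|\mathsf K_*|+|\xi||\nabla\mathsf K_*|\le\frac{C_*}{N|\xi|},\qquad |\mathsf B_*|+|\xi||\nabla\mathsf B_*|\le C_*\min(R,|\xi|).
\end{equation}
Here and below, $C_*$ denotes constants that depend on $\rho_0$, $T$, $\eta$ and $h_*$.

Let $A(t)$ be a continuous trace-free matrix with $|A|\le\|\nabla u\|_\infty$. Consider
\begin{equation}\label{3body}
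\dot y_i=F_i(t,y):=Ay_i+\sum_{j\ne i}\big(\mathsf K_*(y_i-y_j)+\mathsf B_*(y_i-y_j)A\big),\qquad i=1,2,3 .
\end{equation}
Write $y_{ij}=y_i-y_j$. For $\{i,j,k\}=\{1,2,3\}$, the parities give
\begin{equation}\label{diff}
F_i-F_j=Ay_{ij}+2\mathsf B_*(y_{ij})A+\big(\mathsf B_*(y_{ik})-\mathsf B_*(y_{jk})\big)A+\mathsf K_*(y_{ik})-\mathsf K_*(y_{jk}).
\end{equation}
So $(\xi,\xi')=(y_{21},y_{31})$ solves a closed system in $\R^6$, whose vector field we call $\mathbf b$.

\begin{lemma}\label{flux}
Let $\mathcal Z=\{(\xi,\xi'):N|\xi||\xi'|\le2/L,\ N^{-1}\le|\xi|,|\xi'|\le1\}$. The set of initial data whose trajectory meets $\mathcal Z$ during $[0,T]$ has Lebesgue measure at most $C_*N^{-3}L^{-2}\log N$.
\end{lemma}

\begin{proof}
The terms $\mathsf K_*$ contribute $(\div\mathsf K_*)(\xi-\xi')+(\div\mathsf K_*)(\xi'-\xi)=0$ to $\div\mathbf b$. The other terms are Lipschitz by \eqref{star}. Hence $|\div\mathbf b|\le C_*$, and the flow changes volumes by a bounded factor. Moreover
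\[
|\dot\xi|\le C_*\Big(|\xi|+\frac1{N|\xi'|}+\frac1{N|\xi-\xi'|}\Big),
\]
and symmetrically for $\xi'$. Let
\[
f=\chi(NL|\xi||\xi'|/4)\,\gamma(|\xi|)\gamma(|\xi'|),\qquad \gamma(s)=\chi(s/2)(1-\chi(Ns)).
\]
Then $f=1$ on $\mathcal Z$ and $|\xi||\nabla_\xi f|+|\xi'||\nabla_{\xi'}f|\lesssim1$. The support of $f$ lies in
\[
\mathcal Z'=\{N|\xi||\xi'|\le4/L,\ (2N)^{-1}\le|\xi|,|\xi'|\le2\}.
\]
A trajectory $z$ that meets $\mathcal Z$ satisfies $1\le f(z(0))+\int_0^T|\mathbf b\cdot\nabla f|(t,z(t))\,dt$. Integrating over $z(0)$, we bound the measure in question by
\[
C_*\int_{\mathcal Z'}\Big(1+\frac1{N|\xi||\xi'|}+\frac1{N|\xi-\xi'|}\Big(\frac1{|\xi|}+\frac1{|\xi'|}\Big)\Big)d\xi\,d\xi'.
\]
The second term dominates the first on $\mathcal Z'$. It also dominates the third after integration, since the angular average of $|\xi-\xi'|^{-1}$ is $1/\max(|\xi|,|\xi'|)$. Finally
\[
\int_{\mathcal Z'}\frac{d\xi\,d\xi'}{N|\xi||\xi'|}\lesssim\frac1N\int_{1/(2N)}^2\frac{s\,ds}{(NLs)^2}\lesssim\frac{\log N}{N^3L^2}.\qedhere
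\]
\end{proof}

\subsection{Case of small radii}
We take $\eta$ small in terms of $T$ and $\rho_0$, then $h_*$ small in terms of $\eta$, $T$ and $\rho_0$, and then $N$ large. The first two conditions are specified in Step 4.

\subsubsection*{Step 1. Good initial data}
Outside an event of probability $O(\eta)+o(1)$, the following properties hold at time $0$, where $i,j,k$ denote arbitrary distinct indices.
\begin{enumerate}
\item[(A1)] $d_{\min}\ge\eta N^{-2/3}$ and $W_1(0)\le N^{-0.3}$.
\item[(A2)] Every ball of radius $N^{-1/3}$ contains at most $\log N$ centres. Every ball of radius $N^{-0.45}$ contains at most three.
\item[(A3)] $Nd_{ij}d_{ik}\ge2/L$. If $Nd_{ij}d_{ik}\le\Gamma^2$, then no other centre is within $N^{-0.45}$ of $x_i$, $x_j$ or $x_k$.
\item[(A4)] If $d_{ik}\le1/(\eta NR)$, then $d_{ij}>(2+\eta^4)R$.
\item[(A5)] For the solution of \eqref{3body} that starts from $(x_i,x_j,x_k)$, with $A(t)=\nabla u(t,Y_t(x_i))$, the point $(\xi,\xi')$ stays outside $\mathcal Z$ during $[0,T]$.
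\end{enumerate}
All of these follow from \eqref{marg} and union bounds. Property (A1) fails with probability $O(\eta^3)+o(1)$, where we also use \eqref{initW}. The probability that some ball of radius $r$ contains $l$ centres is at most $2N(CNr^3)^{l-1}/l!$, which gives (A2).

For $s\le N$, the set $\{N|\xi||\xi'|\le s,\ |\xi|,|\xi'|\ge1/N\}$ has measure $O(s^3N^{-3}\log N)$. So the probability that (A1) holds and (A3) fails is $O(L^{-3}\log N+\Gamma^6N^{-0.35}\log N)=o(1)$. Property (A4) fails with probability $O(N^3\eta^4R^3(\eta NR)^{-3})=O(\eta)$. For (A5) we first fix $x_i$, which determines $A$, and then apply Lemma \ref{flux}. The failure probability is at most $C_*L^{-2}\log N=o(1)$.

We fix a configuration that satisfies (A1)--(A5). Let $T^*\in(0,T]$ be the largest time up to which, for all distinct $i,j,k$,
\begin{equation}\label{stop}
Nd_{ij}(t)d_{ik}(t)\ge\frac1L,\qquad \frac1\Gamma\le\frac{d_{ij}(t)}{d_{ij}(0)}\le\Gamma,\qquad W_1(t)\le N^{-1/4}.
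\end{equation}

\subsubsection*{Step 2. The velocities up to time $T^*$}
Let $t\le T^*$ and
\[
\bar u(x)=\frac1N\sum_k\Big(1-\chi\Big(\frac{|x-x_k|}\tau\Big)\Big)K(x-x_k).
\]
We claim that
\begin{equation}\label{far}
\|\bar u-u\|_{W^{1,\infty}}\le N^{-0.04},\qquad \max_i\frac1N\sum_{k:\,d_{ik}>\tau}d_{ik}^{-2}\lesssim1,
\end{equation}
and that
\begin{equation}\label{V}
\begin{gathered}
V_i=\kappa g+\bar u(x_i)+\sum_{k\ne i}\big(\mathsf K(x_i-x_k)+\mathsf B(x_i-x_k)\nabla u(x_i)\big)+e_i,\\
|e_i|\le N^{-1/2},\qquad |e_i-e_j|\lesssim N^{-0.04}d_{ij},
\end{gathered}
\end{equation}
where at most two indices $k$ contribute to the sum.

Centres that lie in a ball of radius $r$ at time $t$ started in a ball of radius $2\Gamma r$. By (A2), a closed ball of radius $\tau$ contains at most three centres, and a ball of radius $r\ge N^{-1/3}$ contains at most $N^{1+o(1)}r^3$. Summing over dyadic shells, we get for all $x$ and $0<s<r$
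\begin{equation}\label{shell}
\frac1N\sum_{k:\,s\le|x-x_k|\le r}|x-x_k|^{-2}\le N^{o(1)}\Big(\frac1{Ns^2}+r\Big).
\end{equation}
To prove \eqref{far}, split the kernels $K$, $\nabla K$ and $|x|^{-2}$ with a smooth cutoff at the scale $r=N^{-0.05}$. The outer parts have Lipschitz constant $O(r^{-3})$. Replacing $\rho^N$ by $\rho$ in these parts therefore costs $O(r^{-3}W_1(t))=O(N^{-0.1})$. The inner parts contribute $O(r)$ for $\rho$. For the particles they contribute $N^{o(1)}(N^{-0.08}+r)$, by \eqref{shell} with $s=\tau/2$. This proves \eqref{far}.

To prove \eqref{V}, we use the clusters of the configuration at time $t$, with $\delta=N^{-0.51}$. By \eqref{stop} they have at most two elements. By \eqref{shell}, $\Sigma_{1,2}\le N^{0.02+o(1)}$. Since $\Sigma_{5,3}\le16\Sigma_{1,2}/\delta$ and $\phi\le N^{-0.95}$, we have $\varepsilon\lesssim N^{-0.14}$. Proposition \ref{reflection} gives
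\[
|r_a(x_i)|\le N^{-0.62},\qquad \|\nabla r_a\|_{L^\infty(\cO_a)}\le N^{-0.11},\qquad |r_a(x_i)-r_{a'}(x_j)|\le N^{-0.11}d_{ij}.
\]
For $i\in a$, define $e_i$ by the first line of \eqref{V}, and write $e_i=r_a(x_i)+e_i'$. It suffices to show that $|e_i'|\lesssim N^{-0.62}$ and $|e_i'|\lesssim N^{-0.04}\min_{k\ne i}d_{ik}$. We start from \eqref{split}. By \eqref{SB} and \eqref{repr},
\begin{gather*}
[(I-Q_a)v_a]_i=\kappa g+\sum_{k\in a\setminus\{i\}}\mathsf K(x_i-x_k),\\
\psi_a(x_i)=\bar u(x_i)+\frac1N\sum_{k\notin a}\chi\Big(\frac{d_{ik}}\tau\Big)K(x_i-x_k)+r_a(x_i).
\end{gather*}
Call a pair \emph{tight} if $d_{ij}\le N^{-0.55}$.

Suppose first that $i$ belongs to no tight pair. The error in \eqref{second} is at most $N^{-0.62}$. The terms $\mathsf B$ are $O(R)$. By \eqref{two1}, replacing $\chi K/N$ by $\mathsf K$ for $k\notin a$ costs $O(R^2/(N\delta^3))=O(N^{-0.77})$. Hence $|e_i'|\lesssim N^{-0.62}\le N^{-0.07}\min_{k\ne i}d_{ik}$.

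Suppose now that $a=\{i,j\}$ is tight. By \eqref{stop}, all other centres are at distance at least $N^{-0.45}/L\gg\tau$ from $x_i$ and $x_j$. So $\psi_a=\bar u+r_a$ on $\cO_a$. By \eqref{far} and the H\"older continuity of $\nabla u$, we have $|\nabla\psi_a-\nabla u(x_i)|\lesssim N^{-0.04}$ on $\cO_a$. Subtract from $\psi_a$ a field of $\cH$ whose gradient on $\cO_a$ is $\nabla u(x_i)$, and apply Lemma \ref{cluster}(i) and \eqref{trace} to the difference. With \eqref{SB} this gives
\[
[(I-Q_a)\psi_a]_i=\psi_a(x_i)+\mathsf B(x_i-x_j)\nabla u(x_i)+O(N^{-0.04}R).
\]
Thus $|e_i'|\lesssim N^{-0.04}R$, and \eqref{V} is proved.

\subsubsection*{Step 3. Distances and Wasserstein estimate}
In $V_i-V_j$ the terms $\mathsf K(x_i-x_j)$ and $\mathsf K(x_j-x_i)$ cancel. For $k\ne i,j$, \eqref{stop} gives $|\mathsf K(x_i-x_k)|+|\mathsf K(x_j-x_k)|\lesssim Ld_{ij}$. These terms are also $O(1/(NR))$, and they vanish if the pair $\{i,j\}$ is tight. All other terms of $V_i-V_j$ are $O(d_{ij})$. So there is $C_0=C_0(\rho_0)$ such that on $[0,T^*]$
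\begin{equation}\label{lip}
\begin{gathered}
|V_i-V_j|\le C_0Ld_{ij},\qquad |V_i-V_j|\le C_0\Big(d_{ij}+\frac1{NR}\Big),\\
|V_i-V_j|\le C_0d_{ij}\quad\text{for tight pairs}.
\end{gathered}
\end{equation}
By the first bound, distances change at most by a factor $e^{C_0LT}<\Gamma$. By the third bound and (A1),
\begin{equation}\label{dmin}
d_{\min}(t)\ge\eta\,e^{-C_0t}N^{-2/3}.
\end{equation}
We apply Lemma \ref{wass} with the relation $d_{ij}\le\tau$. By \eqref{far}, \eqref{V} and \eqref{dmin}, we may take $m=3$, $S\lesssim1$ and $\mathfrak e\lesssim\eta^{-1}e^{C_0T}N^{-1/3}$. In view of \eqref{lowerW}, this proves \eqref{main1} and \eqref{main2} on $[0,T^*]$. In particular $W_1(t)<N^{-1/4}$ there. Finally, $|V_i-\kappa g-u(x_i)|\le2N^{-0.04}$, so that
\begin{equation}\label{traj}
|x_i(t)-Y_t(x_i(0))|\le C_*N^{-0.04}.
\end{equation}

It remains to prove that $T^*=T$. Suppose not. The last two conditions in \eqref{stop} are strict at $T^*$. Hence, after relabelling,
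\begin{equation}\label{sat}
Nd_{12}(T^*)d_{13}(T^*)=1/L .
\end{equation}

\subsubsection*{Step 4. The critical triple is isolated and far from contact}
By \eqref{stop} and \eqref{sat}, $Nd_{12}(0)d_{13}(0)\le\Gamma^2$. By (A3), all other centres stay at distance at least $N^{-0.45}/\Gamma>\tau$ from $x_1,x_2,x_3$ during $[0,T^*]$. By \eqref{dmin} and \eqref{sat}, the diameter of the triple is at most $C_*\Gamma^2N^{-1/3}$ on this interval.

Since $d_{12},d_{13}>2R$, \eqref{sat} also shows that the three mutual distances are at most $1/(NR)$ at time $T^*$. By the second bound in \eqref{lip}, they are at most $2e^{C_0T}/(NR)$ at time $0$. We require that $2e^{C_0T}\le1/\eta$ and $\eta^4<h_0$. Then, by (A4), each of the three gaps $h=d_{ij}/R-2$ is initially larger than $\eta^4$.

While $h<h_0$, the pair is tight. With $\zeta=(x_i-x_j)/R$, formula \eqref{V} then reads
\[
\dot\zeta=\nabla u(x_i)\zeta+2\cB(\zeta)\nabla u(x_i)+O(N^{-0.04}).
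\]
By \eqref{two3}, $|\dot h|\le C_1(h|\log h|^{1/2}+N^{-0.04})$ with $C_1=C_1(\rho_0)$. We choose $h_*$ so that
\[
\int_{h_*}^{\eta^4}\frac{dh}{h|\log h|^{1/2}}>2C_1T .
\]
For large $N$, the three gaps then stay above $h_*$ on $[0,T^*]$. So $\mathsf K=\mathsf K_*$ and $\mathsf B=\mathsf B_*$ along the triple.

\subsubsection*{Step 5. Comparison with the three-body problem}
Let $x=(x_1,x_2,x_3)$ and $A(t)=\nabla u(t,Y_t(x_1(0)))$. By \eqref{far}, \eqref{traj} and Step 4, both $\nabla\bar u$ and $\nabla u$ are within $C_*N^{-0.02}$ of $A(t)$ on the convex hull of the triple. Hence \eqref{V} gives, for $i,j\in\{1,2,3\}$,
\[
\big|V_i-V_j-(F_i-F_j)(t,x)\big|\le C_*N^{-0.02}d_{ij}.
\]
Let $y$ solve \eqref{3body} with $y(0)=x(0)$. We measure the error in relative terms:
\[
\omega(t)=\max_{1\le i<j\le3}\frac{|y_{ij}-(x_i-x_j)|}{d_{ij}} .
\]
As long as $\omega\le\frac12$, formulas \eqref{diff}, \eqref{star} and \eqref{stop} yield
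\[
\big|(F_i-F_j)(t,y)-(F_i-F_j)(t,x)\big|\le C_*\omega\Big(d_{ij}+R+\frac1{Nd_{ik}}+\frac1{Nd_{jk}}\Big)\le C_*L\,\omega\,d_{ij}.
\]
With the first bound in \eqref{lip}, we obtain $\dot\omega\le C_*(L\omega+N^{-0.02})$ almost everywhere. Since $\omega(0)=0$ and $L=o(\log N)$,
\[
\omega(t)\le e^{C_*LT}N^{-0.02}=o(1)\qquad\text{on }[0,T^*].
\]
By \eqref{sat} and \eqref{dmin}, it follows that $(y_{21},y_{31})(T^*)\in\mathcal Z$. This contradicts (A5). Hence $T^*=T$, and \eqref{main1} and \eqref{main2} hold on $[0,T]$. The convergence in probability follows from \eqref{initW}. \qed

\section{Proof of Theorem \ref{thm3}}\label{s6}

We arrange the spheres in a frame that lubrication keeps rigid, whereas the solution of \eqref{TS} deforms. The use of the logarithm of a gap to measure adhesion is familiar from gluey particle models \cite{Le}.

\subsection{Step 1. The limiting cube deforms}
We have $\rho(t)=\mathbf 1_{Y_t([0,1]^3)}$, and $Y_t$ is a $C^1$ diffeomorphism. The tangent cone of $Y_t([0,1]^3)$ at $Y_t(0)$ is $\nabla Y_t(0)\R_+^3$. If this set is a cube, then $Y_t(0)$ is one of its corners and $\partial_1Y_t(0)\cdot\partial_2Y_t(0)=0$. But the derivative of this product at $t=0$ is
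\[
(\partial_1u_2+\partial_2u_1)(0,0)=\frac3{4\pi}\int_{[0,1]^3}\frac{y_1y_2y_3}{|y|^5}\,dy>0 .
\]
So for some $t_0>0$ the set is not a cube. By compactness, $\rho(t_0)$ is at $W_1$ distance at least $2c>0$ from every isometric image of $\rho_0$. Neither $t_0$ nor $c$ depends on $\kappa$.

\subsection{Step 2. The frame}
Let $R=1/(2nk)$. Let $X^*$ consist of the points of $2R\mathbb Z^3\cap[0,1]^3$ that have at least two coordinates in $\frac1n\mathbb Z$. Then $N\asymp n^3k$, $NR\asymp n^2$ and $\phi\asymp k^{-2}$. Each half-open grid cell of side $1/n$ in $[0,1)^3$ contains $3k-2$ points, and the remaining points form a fraction $O(1/n)$. So $X^*$ satisfies the two conditions on the initial data, except that its spheres touch.

The contacts are the pairs of consecutive points on a grid line. All other distances are at least $2\sqrt2R$. We use two properties of $X^*$.

(a) \emph{The linear forms $h_e'$ of the contacts are independent.} Given a contact $e$, move along its grid line all the points of that line on one side of $e$. To first order, this changes only the gap of $e$.

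(b) \emph{A configuration with the same contact distances as $X^*$, and the same angles between contacts at each sphere, is congruent to $X^*$.} Indeed the grid lines stay straight. Each elementary quadrilateral has equal sides and four right angles, so it is a plane square. Thus all edges in a given direction of the grid are represented by one vector, and the three vectors are orthogonal.

\subsection{Step 3. The frame stays rigid}
We fix $n$ and $k$, on which the constants may now depend. We start from $(1+\nu)X^*$ and let $\nu\downarrow0$. Let $\mathcal U$ be the set of configurations whose mutual distances differ from those of $X^*$ by at most $\epsilon$. Up to translations it is compact, and it shrinks to the congruent copies of $X^*$ as $\epsilon\to0$. We fix $\epsilon$ so small that on $\mathcal U$ the set $E$ of Lemma \ref{lub} is the set of contacts and, by (a), there are bounded vectors $Z^e$ with $h'_{e'}(Z^e)=\mathbf 1_{e=e'}$ for $e,e'\in E$. Let $t_\nu$ be the minimum of $t_0$ and the exit time from $\mathcal U$.

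Rescale to $R=1$ and put $\Lambda_e=\int_{h_e}^{h_0}\Theta$. Lemma \ref{lub}, applied with $Z=Z^e$ and $w=u^N$, and formula \eqref{weak} give
\[
|\dot\Lambda_e|\le C\Big(1+\sum_{e'\in E}\Lambda_{e'}\Big)^{1/2}\qquad\text{on }[0,t_\nu].
\]
Initially all the $\Lambda_e$ have the same value $\Lambda^0$, and $\Lambda^0\to\infty$. Hence $\Lambda_e(t)=\Lambda^0+O(\sqrt{\Lambda^0})$. So the gaps of all contacts tend to $0$, uniformly on $[0,t_\nu]$.

By Lemma \ref{roll}, $V_j-V_i=\Omega_i\times(x_j-x_i)+o(1)$ for every contact $\{i,j\}$. For two contacts $\{i,j\}$ and $\{i,j'\}$, the time derivative of $(x_j-x_i)\cdot(x_{j'}-x_i)$ therefore tends to $0$ uniformly. By (b) and compactness, the configuration at time $t_\nu$ is within $o(1)$ of a congruent copy of $X^*$. In particular $t_\nu=t_0$ for small $\nu$.

Thus $\rho^N(t_0)$ is within $C/n+o(1)$ of an isometric image of $\rho_0$, with $C$ universal. For $n$ large and $\nu$ small, Step 1 gives $W_1(\rho^N(t_0),\rho(t_0))\ge c$. \qed

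\appendix
\section{Technical lemmas}

\begin{lemma}\label{packing}
In Definition \ref{defcl}, let $\delta=cN^{-1/3}$, and assume that $N^{-1}\sum_bm_b^{25}\le M$. Then, with $C=C(c,M)$,
\[
\Sigma_{1,2}(r)\le\Sigma_{5,2}(r)\le C\min(r,1)^{2/5},\qquad \Sigma_{5,3}\le Cm^5\log N .
\]
\end{lemma}

\begin{proof}
Fix $i$, and pick in each cluster $b\not\ni i$ a centre nearest to $x_i$. These points and $x_i$ are $\delta$-separated. So the $l$-th smallest of the distances $d_b(x_i)$ is at least $(l/N)^{1/3}/C$, and at most $CN\min(r,1)^3$ of them are smaller than or equal to $r$. Hence
\[
\frac1N\sum_{b\not\ni i}d_b(x_i)^{-3}\le C\log N,\qquad \frac1N\sum_{b\not\ni i,\ d_b(x_i)\le r}d_b(x_i)^{-5/2}\le C\min(r,1)^{1/2}.
\]
The first bound gives the estimate of $\Sigma_{5,3}$. The second gives that of $\Sigma_{5,2}(r)$, by H\"older's inequality with exponents $5$ and $5/4$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lub}]
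By linearity we may assume that $|Z_1|=1$ and that $Z_j=0$ for $j\ne1$.

\textbf{1. The test function.} Fix a smooth nondecreasing function $\beta\le1/50$ such that $\beta(r)\le1-\sqrt{1-r^2}$ on $[0,1]$, with equality on $[0,\frac1{10}]$. Let $P(s)=(2+3s-s^3)/4$ on $[-1,1]$, extended by $0$ and $1$ to a $C^{1,1}$ function. For each $j$ whose gap $h$ with $B_1$ is less than $1$, take cylindrical coordinates $(r,\theta,z)$ centred at $(x_1+x_j)/2$, with $e_z$ pointing to $x_1$. Set
\[
H(r)=h/2+\beta(r),\qquad \chi_j=P(z/H(r)).
\]
Then $\chi_j=1$ on $B_1$ and $\chi_j=0$ on $B_j$. Let $\chi_0$ be a cutoff that equals $1$ on $B(x_1,\frac32)$ and vanishes outside $B(x_1,2)$, and let $\chi=\chi_0\prod_j\chi_j$. If $h<h_0$, we call $\cN_j=\{r<\frac1{10},\ |z|<H(r)\}$ a neck. Outside the necks, $\chi$ has bounded derivatives up to order two.

Let $\cN_j$ be a neck, let $l\ne1,j$ satisfy $d_{1l}<3$, and put $n_l=(x_l-x_1)/d_{1l}$. As $d_{jl}>2$, the law of cosines gives $n_j\cdot n_l\le0.76$. So $(x-x_1)\cdot n_l\le0.87$ on $\cN_j$. On the other hand, $\chi_l=1$ wherever $(x-x_1)\cdot n_l\le0.98$. Hence $\chi=\chi_j$ on $\cN_j$, and the necks are at mutual distance at least $0.1$.

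We add to $\frac12Z_1\times(x-x_1)$ the gradients of quadratic polynomials cut off near each neck. In this way we obtain a field $\mathcal A$, bounded in $C^2(B(x_1,2))$, such that $\curl\mathcal A=Z_1$ and
\[
\mathcal A=\tfrac12(Z_1\cdot e_z)\,r\,e_\theta+z\,Z_1\times e_z\qquad\text{in each neck}.
\]
The field $\varphi=\curl(\chi\mathcal A)\in\cH$ equals $Z_1$ on $B_1$ and vanishes on the other balls. Its gradient is bounded outside the necks.

\textbf{2. Estimates in a neck.} Consider the neck of $e=\{1,j\}$, where $H\asymp h+r^2$ and $Z_1\cdot e_z=h_e'(Z)$. Each derivative of $\chi$ in $z$ costs a factor $H^{-1}$, and each horizontal derivative costs $H^{-1/2}$. The two terms of $\mathcal A$ are $O(H^{1/2})$ and $O(H)$. It follows that $\nabla\varphi=O(H^{-1})$, except for the term
\[
-\tfrac12h_e'(Z)\,r\,\partial_z^2\chi=\tfrac34h_e'(Z)\,rzH^{-3}
\]
in $\partial_z\varphi_r$. Both are bounded in $L^1(\cN_j)$, and $\int_{\cN_j}H^{-2}\lesssim|\log h|$. So we only have to integrate the exceptional term against $\partial_zw_r$.

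The radial component of a rigid motion has mean zero on every circle around the axis. Also, incompressibility gives $\int_0^{2\pi}\int_{-H}^Hw_r\,r\,dz\,d\theta=-\pi r^2h_e'(w)$. An integration by parts in $z$ therefore yields
\[
\int_{\cN_j}\tfrac34\,rzH^{-3}\,\partial_zw_r=\Theta(h)\,h_e'(w),\qquad \Theta(h)=\frac{3\pi}4\int_0^{1/10}\frac{r^3\,dr}{H(r)^3}\asymp\frac1h .\qedhere
\]
\end{proof}

\begin{lemma}\label{roll}
Let $w\in\cH$ be rigid on two unit balls $B_i$, $B_j$ with gap $h$, with velocities $(V_i,\Omega_i)$ and $(V_j,\Omega_j)$. Then $|V_j-V_i-\Omega_i\times(x_j-x_i)|\le o(1)\|w\|$ as $h\to0$, uniformly in $w$.
\end{lemma}

\begin{proof}
By weak compactness it suffices to show that the left side vanishes when $h=0$. Use coordinates $(y,z)\in\R^2\times\R$ centred at the contact point, with $B_j$ on top, and let $H=1-\sqrt{1-|y|^2}$. Subtract the rigid motion of $B_i$. Then $w=0$ on $B_i$ and $w=b+\Omega\times(y,z)$ on $B_j$. We show that $b=0$ and that $\Omega$ is vertical, so that $w(x_j)=0$.

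Let $\cN^s=\{|y|<s,\ |z|<H\}$, which has volume $O(s^4)$. As $s\to0$, we have $\int_{\cN^s}|\partial_zw|=o(s^2)$ by the Cauchy--Schwarz inequality. Integration along vertical segments gives
\[
\int_{|y|<s}|w(y,H)|\,dy=o(s^2),\qquad \int_{\cN^s}|w|=o(s^4).
\]
The first estimate shows that $b=0$. Now test $\div w=0$ against $f=y_1\chi(|y|/s)$, where $\chi\ge0$ is a cutoff supported in $[0,1]$. Since $\nabla f$ is bounded, the second estimate gives
\[
o(s^4)=\int_{\cN^s}w\cdot\nabla f=\int f(y)\big(\Omega_1y_2-\Omega_2y_1+O(|y|^3)\big)\,dy=-c\,\Omega_2s^4+O(s^6),
\]
with $c>0$. Hence $\Omega_2=0$, and in the same way $\Omega_1=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

\bibitem{DG} M. Duerinckx and A. Gloria, \emph{Continuum percolation in stochastic homogenization and the effective viscosity problem}, Arch. Ration. Mech. Anal. 247 (2023).

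\bibitem{FG} N. Fournier and A. Guillin, \emph{On the rate of convergence in Wasserstein distance of the empirical measure}, Probab. Theory Related Fields 162 (2015), 707--738.

\bibitem{GG} D. G\'erard-Varet and A. Girodroux-Lavigne, \emph{Homogenization of stiff inclusions through network approximation}, Netw. Heterog. Media 17 (2022).

\bibitem{Ha} M. Hauray, \emph{Wasserstein distances for vortices approximation of Euler-type equations}, Math. Models Methods Appl. Sci. 19 (2009), 1357--1384.

\bibitem{HSa} M. Hillairet and L. Sabbagh, \emph{Global solutions to coupled (Navier-)Stokes Newton systems in $\R^3$}, Asymptot. Anal. 132 (2023), 217--243.

\bibitem{HT} M. Hillairet and T. Takahashi, \emph{Collisions in three-dimensional fluid structure interaction problems}, SIAM J. Math. Anal. 40 (2009), 2451--2477.

\bibitem{Ho} R. M. H\"ofer, \emph{Sedimentation of inertialess particles in Stokes flows}, Comm. Math. Phys. 360 (2018), 55--101.

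\bibitem{HPS} R. M. H\"ofer, C. Prange and F. Sueur, \emph{Motion of several slender rigid filaments in a Stokes flow}, arXiv:2106.03447.

\bibitem{HS1} R. M. H\"ofer and R. Schubert, \emph{The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021); arXiv:2008.04813.

\bibitem{HS2} R. M. H\"ofer and R. Schubert, \emph{Sedimentation of particles with very small inertia I: Convergence to the transport-Stokes equation}, arXiv:2302.04637.

\bibitem{HS3} R. M. H\"ofer and R. Schubert, \emph{Propagation of chaos for first-order mean-field systems with non-attractive moderately singular interaction}, arXiv:2509.14022.

\bibitem{JO} P.-E. Jabin and F. Otto, \emph{Identification of the dilute regime in particle sedimentation}, Comm. Math. Phys. 250 (2004), 415--432.

\bibitem{KK} S. Kim and S. J. Karrila, \emph{Microhydrodynamics: Principles and Selected Applications}, Butterworth-Heinemann, 1991.

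\bibitem{Le} A. Lefebvre, \emph{Numerical simulation of gluey particles}, arXiv:0802.2816.

\bibitem{Luke} J. H. C. Luke, \emph{Convergence of a multiple reflection method for calculating Stokes flow in a suspension}, SIAM J. Appl. Math. 49 (1989), 1635--1651.

\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{Me} A. Mecherbet, \emph{Sedimentation of particles in Stokes flow}, Kinet. Relat. Models 12 (2019), 995--1044; arXiv:1806.07795.

\bibitem{NS} Q. H. Nguyen and S. Serfaty, \emph{Singular mean-field limits via a multiscale mollification metric}, arXiv:2607.10686.

\end{thebibliography}

\end{document}
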